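\documentclass[12pt,a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\title{Counting hyperelliptic curves with non-simple Jacobian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newcommand{\epsi}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
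\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\theoremstyle{definition}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}

\begin{document}

\maketitle

\section{Introduction}

Let $g\geq 2$ and put $n=2g+2$. A binary form $f\in\ZZ[x,z]$ of degree $n$ with distinct roots defines a hyperelliptic curve
\[
C_f:\ y^2=f(x,z)
\]
of genus $g$, whose Jacobian we denote by $J_f$. Writing $|f|$ for the largest modulus of a coefficient of $f$, we shall study the counting functions
\begin{align*}
S_g(B)&:=\#\{f;\ |f|\leq B,\ J_f \text{ is not simple}\},\\
E_g(B)&:=\#\{f;\ |f|\leq B,\ \End(J_f)\neq\ZZ\}.
\end{align*}
(Simplicity and endomorphisms are always understood over an algebraically closed field.) Trivially, $S_g(B)\leq E_g(B)\ll B^{2g+3}$. If $f=h(x^2,z^2)$, then $C_f$ covers the curve $y^2=h(u,1)$ of genus $\lfloor g/2\rfloor$, and these forms show that $S_g(B)\gg B^{g+2}$.

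Zarhin \cite{Zarhin} proved that $\End(J_f)=\ZZ$ whenever $f$ has Galois group $S_n$ or $A_n$, so any quantitative form of Hilbert's irreducibility theorem bounds $E_g(B)$. This cannot save more than one power of $B$, since $\gg B^{2g+2}$ forms have a rational root. A general theorem of Masser \cite{Masser} places the forms counted by $E_g(B)$ on a hypersurface of degree $(\log B)^{O(1)}$, and gives
\begin{equation}
\label{eq:masser}
E_g(B)\ll B^{2g+2}(\log B)^{O(1)}.
\end{equation}
Much more is known for families with one parameter. Following work of Kowalski \cite{Kowalski}, it was shown by Ellenberg, Elsholtz, Hall and Kowalski \cite{EEHK} that a pencil $y^2=h(x)(x-t)$ has only finitely many non-simple rational fibres, and they also gave an effective bound that is uniform in $h$. (See Fu \cite{Fu} for further results on one-parameter families.) Summing over such pencils again saves only about one power of $B$. As far as we are aware, the order of magnitude of $S_g(B)$ has not been determined for any $g$.

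We shall prove an asymptotic formula in every genus. To describe the leading constant, let $\cL$ be the set of primitive lattices $\Lambda$ of rank two, consisting of integral binary quadratic forms and having no common root. Choosing a basis $P,Q$ of each $\Lambda$, we put
\begin{equation}
\label{eq:constant}
c_g:=\sum_{\Lambda\in\cL} v(\Lambda),\quad
v(\Lambda):=\vol\Big\{a\in\RR^{g+2};\ \Big|\sum_{i=0}^{g+1}a_iP^{g+1-i}Q^i\Big|\leq 1\Big\}.
\end{equation}
The terms are positive and independent of the bases, and the series will be seen to converge. We also put
\[
\delta_g:=\frac12-\frac{1}{\sqrt{\max\{5,g+1\}}}>0.
\]

\begin{thm}
\label{thm:simple}
For every $g\geq 2$ and $\epsi>0$, we have
\[
S_g(B)=c_gB^{g+2}+O_{g,\epsi}\big(B^{g+2-\delta_g+\epsi}\big).
\]
\end{thm}

From genus three onwards, we can treat arbitrary endomorphisms.

\begin{thm}
\label{thm:end}
For every $g\geq 3$ and $\epsi>0$, we have
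\[
E_g(B)=c_gB^{g+2}+O_{g,\epsi}\big(B^{g+2-\delta_g+\epsi}\big).
\]
\end{thm}

\begin{rem*}
In both theorems, the main term counts the curves that have a non-hyperelliptic involution, and all other curves are absorbed by the error term. The saving over the trivial bound is $B^{g+1}$, against essentially $B$ in \eqref{eq:masser}. We do not obtain Theorem \ref{thm:end} for $g=2$; see Section \ref{sec:remarks}.
\end{rem*}

Some terminology will help us to outline the argument.

\begin{notation*}
Let $\cP_d$ be the space of binary forms of degree $d$, and $\cU\subset\cP_n$ the open set of forms with distinct roots. Varieties are taken over $\overline\QQ$, and the degree of a locally closed variety is that of its projective closure. For a subset $X$ of an affine space, $N(X,B)$ is the number of integer points of $X$ with coordinates in $[-B,B]$, where $B\geq2$. Implied constants may always depend on $g$ and $\epsi$.

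The group $\GL_2$ acts on $\cU$ by substitution. Its orbits have dimension $4$, and correspond to the isomorphism classes of curves. We call a closed subset of $\cU$ \emph{invariant} if it is a union of orbits. An example is the set $\cI$ of all $f$ for which $C_f$ has a non-hyperelliptic involution. Equivalently, $\cI$ consists of the $f\in\cU$ of the shape $G(P,Q)$, where $P,Q\in\cP_2$ and $G\in\cP_{g+1}$.

If $g\geq3$, an endomorphism of $J_f$ will be called \emph{exceptional} if it does not lie in $\ZZ$. If $g=2$, it will be called exceptional if it is neither zero nor an isogeny. A form $f\in\cU(\CC)$ is exceptional if $J_f$ has an exceptional endomorphism.
\end{notation*}

The exceptional forms make up a countable union of invariant varieties. Our central estimate concerns a single one of these.

\begin{prop}
\label{prop:main}
Let $V\subset\cU$ be an irreducible invariant variety, all of whose complex points are exceptional. Then
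\[
N(V\setminus\cI,B)\ll_{V}B^{g+2-\delta_g+\epsi}.
\]
\end{prop}

Such a variety has dimension at most $g+4$. This value is attained by $\cI$, but also by the loci of curves that cover an elliptic curve with any given degree. We therefore have to save more than two powers of $B$ over the trivial bound on $V$. In dimension $g+3$ or less, the determinant method suffices, because an invariant variety has no linear divisors. In dimension $g+4$, we use Hodge theory to show that there are no examples other than those just mentioned. An elliptic factor of $J_f$ then restricts the Galois group of $f$, and the count reduces to one of norm forms from fields of degree at most four. The infinitesimal study of Jacobians with extra endomorphisms goes back at least to Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT}, and we also use the parity argument behind Pirola's rigidity theorem for hyperelliptic curves \cite{Pirola}.

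To pass from the countable union to finitely many varieties, we choose a large auxiliary prime $\ell$. Exceptional forms lift to covers of level $\ell$, as in \cite{EEHK}, and we apply the determinant method on these covers, repeating the process in each dimension. This way of combining the determinant method with covers of large degree is due to Ellenberg, Lawrence and Venkatesh \cite{ELV}, who used it for integral points on moduli spaces; see also Brunebarbe and Maculan \cite{BM}.

Section \ref{sec:prelim} contains the counting results that we need. Proposition \ref{prop:main} is proved in Section \ref{sec:prop}, and the two theorems in Section \ref{sec:main}.

\section{Preliminary estimates}
\label{sec:prelim}

An irreducible variety $X\subset\Aff^M$ of dimension $m$ and degree $d$ satisfies the trivial bound $N(X,B)\ll_{M,d}B^m$. If $d\geq 2$, then Pila \cite{Pila} has shown that
\begin{equation}
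\label{eq:pila}
N(X,B)\ll_{M,d}B^{m-1/2+\epsi}.
\end{equation}
We shall also use the elementary fact that a non-zero polynomial of bounded degree has
\begin{equation}
\label{eq:SZ}
O\big(B_1\dotsm B_M/\min_iB_i\big)
\end{equation}
integer zeros in a box with sides $B_1,\dotsc,B_M\gg1$. Note that if an irreducible variety is not defined over $\QQ$, then its rational points lie in its intersection with a distinct conjugate. This intersection has smaller dimension and bounded degree.

Next we quote two results from the determinant method. The first is Broberg's generalization \cite{Broberg} of a theorem of Heath-Brown \cite{HB}, in the form used in \cite{ELV}. The second is due to Salberger \cite[Thm.~7.2]{Salberger}.

\begin{lemma}
\label{lem:broberg}
Let $X\subset\PP^M$ be an irreducible variety of dimension $r\geq1$ and degree $d$. Then its rational points of height at most $H$ lie on
\[
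O_{M,d}\big(H^{(r+1)/d^{1/r}+\epsi}\big)
\]
hypersurfaces of degree $O_{M,d}(1)$, none of which contains $X$.
\end{lemma}

\begin{lemma}
\label{lem:salberger}
Let $X\subset\Aff^3$ be a geometrically irreducible surface of degree $d$ over $\QQ$. There are $O_d(B^{1/\sqrt d+\epsi})$ irreducible curves on $X$, of degree $O_d(1)$, that contain all but $O_d(B^{2/\sqrt d+\epsi})$ of the points counted by $N(X,B)$.
\end{lemma}

The remainder of this section concerns forms of two special shapes. A basis $P,Q$ of a lattice of rank two is called reduced if it realizes the Euclidean successive minima. We then write $|P|\asymp X$ and $|Q|\asymp Y$, where $1\leq X\leq Y$ are powers of two.

\begin{lemma}
\label{lem:pencil}
Let $P,Q$ be a reduced basis of a primitive sublattice of $\cP_r(\ZZ)$, and let $F=\sum_{i=0}^ka_iP^{k-i}Q^i$ with $a_i\in\RR$. Then $F$ is integral if and only if all the $a_i$ are integers. Moreover,
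\[
|F|\asymp_{k,r}\max_i|a_i|X^{k-i}Y^i.
\]
\end{lemma}

\begin{proof}
If $P$ and $Q$ are linearly independent over some field, then $P/Q$ is transcendental over it, so the forms $P^{k-i}Q^i$ are linearly independent as well. Applied over each $\FF_p$, this gives the first assertion. Applied over $\RR$, it gives the second one by compactness, since the angle between $P$ and $Q$ lies in $[\pi/3,2\pi/3]$.
\end{proof}

We say that a primitive form $F\in\cP_{kr}(\ZZ)$, irreducible over $\QQ$, has \emph{type} $(k,r)$ if its roots can be divided into $k$ blocks of size $r$ that are permuted by the Galois group. We call it \emph{composite} if moreover $F=G(P,Q)$ with $G\in\cP_k(\QQ)$ and $P,Q\in\cP_r(\QQ)$. Counting forms of type $(k,r)$ amounts to counting points of degree $k$ in $\PP^r$, a problem studied by Schmidt \cite{Schmidt}. We need to separate the composite forms from the others.

\begin{lemma}
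\label{lem:norm}
Let $2\leq k\leq 4$ and $r\geq2$, and consider the forms $F$ of type $(k,r)$ with $|F|\leq B$.
\begin{itemize}
\item[(i)] The number of composite ones is $O_r(B^{k+1+\epsi}+B^{2(r+1)/k+\epsi})$.
\item[(ii)] The number of the others is zero if $k=2$, is $O_r(B^{r+1+\epsi})$ if $k=3$, and is $O_r(B^{r+1+\epsi}+B^{9/2+\epsi})$ if $k=4$.
\end{itemize}
\end{lemma}

\begin{proof}
A composite form can be written as in Lemma \ref{lem:pencil}. Irreducibility forces $a_k\neq0$, so that $Y^k\ll B$. For given $X$ and $Y$, there are $O((XY)^{r+1})$ choices of $P,Q$ and
\begin{equation}
\label{eq:countG}
O\big(B^{k+1}(XY)^{-k(k+1)/2}\big)
\end{equation}
choices of the $a_i$. The product is largest at one end of the range $1\leq XY\ll B^{2/k}$, and (i) follows.

In general, $F$ is proportional to $N_{K/\QQ}(\theta)$, where $K$ is a field of degree $k$ and $\theta\in\cP_r(K)$ has one block as its set of roots. If the coefficients of $\theta$ span a $\QQ$-space of dimension at most $2$, then $F$ is composite. So we may assume that they span a space of dimension at least $3$, and in particular that $k\geq3$. Let $\fa$ be the fractional ideal that they generate. By Gauss's lemma and the multiplicativity of the Mahler measure,
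\[
\prod_{\sigma:K\to\CC}|\sigma\theta|\asymp|F|\,N\fa\leq B\,N\fa .
\]

Let $D$, $h_K$ and $R_K$ be the absolute discriminant, class number and regulator of $K$. Multiplying $\theta$ by an element of $K^*$, we may take $\fa$ from a fixed set of ideal class representatives, and we may still multiply by a unit. The logarithmic unit lattice has minimum $\gg1$, so it has a fundamental domain that is covered by $O(R_K)$ unit balls. Hence there are $O(h_KR_K)=O(D^{1/2+\epsi})$ sets
\[
S=\{\alpha\in\fa;\ |\sigma\alpha|\leq t_\sigma\text{ for all }\sigma\},\qquad t_\sigma=t_{\bar\sigma},\quad\prod_\sigma t_\sigma\asymp B\,N\fa,
\]
such that each $\theta$, suitably scaled, has all its coefficients in one of them.

Let $\mu_1\leq\dotsb\leq\mu_k$ be the successive minima of $\fa$ for the norm $\max_\sigma|\sigma\alpha|/t_\sigma$. Minkowski's theorem gives $\prod\mu_i\asymp D^{1/2}/B$, and only sets with $\mu_3\leq1$ are relevant. For $k=3$, it follows that
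\[
\#S\ll BD^{-1/2},\qquad D\ll B^2.
\]
For $k=4$, we observe that a non-zero element $\beta$ of the trace dual of $\fa$ satisfies $\prod_\sigma t_\sigma|\sigma\beta|\gg B/D$. Mahler's transference theorem then gives $\mu_4\ll(D/B)^{1/4}$. As $\#S\ll\max\{1,\mu_4\}BD^{-1/2}$ and $D^{1/2}/B\ll\mu_4$, we obtain
\[
\#S\ll BD^{-1/2}+B^{3/4}D^{-1/4},\qquad D\ll B^3.
\]

There are $O(D^{1+\epsi})$ cubic or quartic fields of absolute discriminant at most $D$, by \cite{DH,Baily,Bhargava}. A dyadic range of $D$ thus contributes $O(D^{3/2+2\epsi}\max(\#S)^{r+1})$ forms. Since $r\geq2$, we have $D^{3/2}(BD^{-1/2})^{r+1}\leq B^{r+1}$. For $1\leq D\ll B^3$ we also have
\[
D^{3/2}(B^{3/4}D^{-1/4})^{r+1}\ll B^{3(r+1)/4}+B^{9/2}.
\]
This proves (ii).
\end{proof}

\section{Proof of Proposition \ref{prop:main}}
\label{sec:prop}

Throughout this section, implied constants may depend on $V$. We begin with two lemmas that use only the action of $\GL_2$. If $V$ is irreducible and invariant, then its closure $\overline V$ in $\cP_n$ is the affine cone over a projective variety $\PP V\subset\PP^n$ of dimension at least $3$. As $\cP_n$ is an irreducible representation, $\PP V$ lies in no hyperplane. In particular, it is not linear unless $V=\cU$.

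\begin{lemma}
\label{lem:cone}
Let $V\subset\cU$ be irreducible and invariant, of codimension $c\geq2$. Then $\PP V$ is not a cone, it contains no linear space as a divisor, and its degree is at least $\max\{5,c+1\}$.
\end{lemma}

\begin{proof}
The vertex of $\PP V$ is an invariant proper linear subspace, and so it is empty.

Suppose that $L\subset\PP V$ is a linear divisor. It is not invariant, so its translates cover a dense subset of $\PP V$. Hence $L$ contains a form with distinct roots. A subspace of codimension $j$ that is stable under a Borel subgroup of $\SL_2$ consists of the multiples of the $j$th power of a linear form. Thus the stabilizer of $L$ contains no Borel subgroup, and has dimension at most one. The translates of $L$ therefore form a family of dimension at least two, and a general point $p\in\PP V$ lies on infinitely many of them. The union of these is dense in $\PP V$ and lies in the embedded tangent space at $p$. This makes $\PP V$ linear, which is impossible.

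Every non-degenerate irreducible variety of codimension $c$ has degree at least $c+1$. By the classification of varieties of degree at most four \cite{SD}, one with $c\geq2$ and dimension at least $3$ is a cone, or is swept out by linear divisors, or is a complete intersection of two quadrics. Only the last case remains to be excluded. In that case the pencil of quadrics would be a two-dimensional $\SL_2$-submodule of $\operatorname{Sym}^2\cP_n^*$. But the constituents of this module have the distinct dimensions $1,5,9,\dotsc,2n+1$.
\end{proof}

\begin{lemma}
\label{lem:small}
If $V\subset\cU$ is invariant and $\dim V\leq g+3$, then
\[
N(V,B)\ll B^{g+2-\delta_g+\epsi}.
\]
\end{lemma}

\begin{proof}
We may take $V$ to be irreducible. If $\dim V\leq g+2$, then \eqref{eq:pila} suffices. We may therefore assume that $V$ has dimension $m=g+3$ and is defined over $\QQ$. Its codimension is $g$, so its degree $d$ is at least $\max\{5,g+1\}$. We shall prove that
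\begin{equation}
\label{eq:small}
N(V,B)\ll B^{m-3/2+1/\sqrt d+\epsi}.
\end{equation}

Choose a general linear map $\pi:\cP_n\to\Aff^{m+1}$ with integer coefficients. It induces a finite birational morphism from $\PP V$ onto a hypersurface $\Phi=0$ of degree $d$. By Bertini's theorem, we may assume that $\Phi_0=\Phi(x_1,x_2,x_3,0,\dotsc,0)$ is absolutely irreducible. The hypersurface is not a cone. Indeed, a general line through a vertex would lift to a line on $\PP V$ through one of the finitely many points above that vertex, and then $\PP V$ would be a cone.

The fibres of $\pi$ on $\overline V$ have bounded size. For each $t\in\ZZ^{m-2}$ with $|t|\ll B$, the surface $\Phi(x_1,x_2,x_3,t)=0$ has leading form $\Phi_0$, so Lemma \ref{lem:salberger} applies to it. Among the curves that it provides, those of degree at least two have $O(B^{1/2+\epsi})$ points each. The same holds for the lines, except for those with a primitive direction vector $h\in\ZZ^3$ satisfying $|h|\leq B^{1/2}$. Leaving these lines aside, the total contribution is
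\[
\ll B^{m-2+\epsi}\big(B^{1/2+1/\sqrt d}+B^{2/\sqrt d}\big),
\]
which is admissible for \eqref{eq:small}.

The remaining directions satisfy $\Phi_0(h)=0$, so there are $O(B^{1/d+\epsi})$ of them, by Lemma \ref{lem:broberg} with $r=1$. For each such $h$, let $V_h$ be the set of $f\in\overline V$ for which $\Phi$ vanishes on the line through $\pi(f)$ with direction $(h,0)$. This is an affine cone of bounded degree, and $V_h\neq\overline V$ because the hypersurface $\Phi=0$ is not a cone. By Lemma \ref{lem:cone}, its components of dimension $m-1$ are not linear. Hence $N(V_h,B)\ll B^{m-3/2+\epsi}$ by \eqref{eq:pila}, uniformly in $h$. Summing over $h$ completes the proof of \eqref{eq:small}.
\end{proof}

We turn to exceptional varieties of larger dimension. The next lemma is a local version of the Castelnuovo--de Franchis theorem, combined with the parity argument of \cite{Pirola}.

\begin{lemma}
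\label{lem:flat}
Let $t\mapsto f_t$ be a holomorphic map from a disc $\Delta$ to $\cU(\CC)$, whose image does not lie in one orbit. Suppose that the curves $C_{f_t}$ carry two linearly independent holomorphic differentials $\omega_1,\omega_2$, depending holomorphically on $t$ and having constant periods. Then all the $C_{f_t}$ cover one curve $C'$, of genus $h$ with $2\leq h<g$.
\end{lemma}

\begin{proof}
Let $\cC\to\Delta$ be the total space and $\iota$ the hyperelliptic involution. Integrating $\omega_i$ along the fibres, starting from a section of Weierstrass points, gives a holomorphic function on $\cC$ that is well defined up to constants. Its differential $\Omega_i$ is a closed holomorphic form that restricts to $\omega_i$ and satisfies $\iota^*\Omega_i=-\Omega_i$. We have $\Omega_1\wedge\Omega_2=\eta_t\wedge dt$, where $\eta_t$ is an $\iota$-invariant holomorphic differential on $C_{f_t}$. Hence $\Omega_1\wedge\Omega_2=0$.

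Thus $\Omega_2=s\Omega_1$ for a meromorphic function $s$ that is non-constant on every fibre. Differentiating gives $ds=s'\Omega_1$ for a meromorphic function $s'$, and differentiating again gives $ds\wedge ds'=0$. Near a general point of the central fibre, $s'$ is therefore a function of $s$ alone. So the irreducible polynomial relation between $s$ and $s'$ on that fibre holds throughout $\cC$. Let $C'$ be the smooth projective curve that this relation defines. Each fibre covers $C'$, and $\omega_1,\omega_2$ are the pull-backs of $ds/s'$ and $s\,ds/s'$. These two differentials must then be holomorphic on $C'$, so $h\geq2$. If $h=g$, all fibres would be isomorphic to $C'$, contrary to our assumption.
\end{proof}

\begin{lemma}
\label{lem:classify}
Let $V$ be as in Proposition \ref{prop:main}. Then $\dim V\leq g+4$. If equality holds and $V\not\subset\cI$, then the Jacobian of a very general member of $V$ contains exactly one elliptic curve through the origin when $g\geq3$, and exactly two when $g=2$.
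\end{lemma}

\begin{proof}
We identify the holomorphic differentials on $C_f$ with $\cP_{g-1}$, by $p\mapsto p\,(z\,dx-x\,dz)/y$. The Kodaira--Spencer map identifies the quotient of $T_f\cU$ by the tangent space of the orbit with $\cP_{2g-2}^*$. Up to a constant factor, the derivative of the period map in a direction $\xi$ is then the bilinear form $(p,q)\mapsto\xi(pq)$ on $\cP_{g-1}$. For non-zero subspaces $U,W\subset\cP_{g-1}$, let $UW$ be the span of their products. Comparing orders of vanishing at a point shows that
\begin{equation}
\label{eq:hopf}
\dim UW\geq\dim U+\dim W-1.
\end{equation}

Assume that $\dim V\geq g+4$. We work in a small ball of smooth points of $V$ around a very general point $f$, so that every element $\psi$ of $\End^0(J_f)=\End(J_f)\otimes\QQ$ extends over the ball. At each point of the ball, let $\cN\subset\cP_{2g-2}$ be the annihilator of the tangent space of $V$. Then
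\begin{equation}
\label{eq:conormal}
\dim\cN=2g+3-\dim V\leq g-1.
\end{equation}
Write $\dagger$ for the Rosati involution. Since $\psi$ is flat, it commutes with the derivative of the period map, and hence
\begin{equation}
\label{eq:commute}
(\psi p)q-p(\psi^\dagger q)\in\cN\qquad(p,q\in\cP_{g-1}).
\end{equation}

Suppose first that all symmetric elements of $\End^0(J_f)$ lie in $\QQ$. Then there is a $\psi\neq0$ with $\psi^\dagger=-\psi$, and $\psi^2$ is a negative rational number. Let $\cP_{g-1}=U\oplus W$ be its eigenspace decomposition. By \eqref{eq:commute}, both $U^2$ and $W^2$ lie in $\cN$. Now \eqref{eq:hopf} and \eqref{eq:conormal} force $\dim U=\dim W=g/2$ and $U^2=W^2=\cN$, with $\dim\cN=g-1$. So $U$ and $W$ have the same base points, and as $U+W=\cP_{g-1}$, they have none. In particular $u:=g/2\geq2$. Since $\dim U^2=2u-1$, Castelnuovo's bound for the number of quadrics through a curve shows that $U$ maps $\PP^1$ onto a rational normal curve. The image of the morphism defined by $\cN$ is isomorphic to this curve, and $U$ is the pull-back of the complete linear system of degree $u-1$ on it. The same holds for $W$. Hence $U=W$, which is absurd.

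There is thus a symmetric $\psi\notin\QQ$. It acts diagonalizably on $\cP_{g-1}$, with real eigenvalues that are not all equal. Divide its eigenspaces into two non-empty groups, with sums $U$ and $W$. By \eqref{eq:commute} we have $UW\subset\cN$, and so \eqref{eq:hopf} and \eqref{eq:conormal} give
\begin{equation}
\label{eq:equality}
\cN=UW,\qquad\dim\cN=g-1,\qquad\dim V=g+4.
\end{equation}
If $g=2$, then $J_f$ is isogenous to a product of two elliptic curves. These are not isogenous to each other, because the members of $V$ have two moduli. The lemma follows in this case, and we now take $g\geq3$.

Suppose that the eigenvalues of some symmetric $\psi\notin\QQ$ have multiplicities other than $(1,g-1)$. We claim that we can arrange that $\dim U\geq2$, and that $U$ has a base point at every point of the ball. If $g\geq4$, we group the eigenspaces so that $2\leq\dim U\leq\dim W$. Were there coprime forms $p_1,p_2\in U$, we would have $p_1W\cap p_2W=0$, since $p_1\notin W$. This would give $\dim UW\geq2\dim W\geq g$, contrary to \eqref{eq:equality}. If $g=3$, there are three eigenvectors $p_1,p_2,p_3$ with distinct eigenvalues, and we take $U=\langle p_1,p_2\rangle$. Then $p_1p_2\in\cN=p_3U$, say $p_1p_2=p_3(\alpha p_1+\beta p_2)$. If $p_1,p_2$ were coprime, we would get $p_2\mid\alpha p_3$ and $p_1\mid\beta p_3$, whence $\alpha=\beta=0$. This is impossible, and the claim follows.

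Evaluation at a base point of $U$ is a non-zero functional that annihilates $U\cP_{g-1}$, and hence $\cN$. So at each point of the ball there is a tangent vector $\xi$ of $V$, not tangent to the orbit, with $\xi(U\cP_{g-1})=0$. On a non-empty open subset, we may choose $\xi$ to be a holomorphic vector field. The Gauss--Manin derivative along $\xi$ maps sections of $U$ to holomorphic differentials. It also commutes with $\psi$, so it preserves $U$. Lemma \ref{lem:flat} therefore applies to the integral curves of $\xi$. We conclude that, on an open subset of $V(\CC)$, each curve $C$ covers a curve $C'$ of genus $h\geq2$ with some degree $e\geq2$.

The canonical image of $C'$ is dominated by that of $C$, so $C'$ is hyperelliptic, and the covering induces a map $\varphi:\PP^1\to\PP^1$ of degree $e$. The branch points of $C\to\PP^1$ are the points of odd ramification index above the $2h+2$ branch points of $C'\to\PP^1$. These $2h+2$ fibres thus contribute at least $((2h+2)e-n)/2$ to the total ramification $2e-2$ of $\varphi$. Consequently $\varphi$ has at most $g-1-e(h-1)$ further branch points, and $C$ depends on at most
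\[
(2h-1)+g-1-e(h-1)=g-(e-2)(h-1)
\]
moduli. The members of $V$ have $g$ moduli, so $e=2$ for a Zariski dense set of them. This means that $V\subset\cI$.

If $V\not\subset\cI$, every symmetric $\psi\notin\QQ$ must therefore have multiplicities $(1,g-1)$. As these are unequal, the eigenvalues of $\psi$ are rational, and $J_f$ contains an elliptic curve $E$. Suppose that it contained a second one, $E'$. Then $E$, its complement in $E+E'$ and the complement of $E+E'$ in $J_f$ would give three orthogonal symmetric idempotents. A combination of these would have three distinct eigenvalues, which is a contradiction.
\end{proof}

One more estimate is needed, for forms with two large factors.

\begin{lemma}
\label{lem:reducible}
Let $V\subset\cU$ be invariant, with $\dim V\leq g+4$. The number of integral $f\in V$ with $|f|\leq B$ that are products of two integral forms of degree at least $3$ is $O(B^{g+3/2+\epsi})$.
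\end{lemma}

\begin{proof}
Fix the degrees of the factors $F_1,F_2$. Since $|F_1||F_2|\ll|F_1F_2|$, a dyadic subdivision lets us assume that $|F_i|\leq B_i$, where $1\leq B_2\leq B_1$ and $B_1B_2\ll B$. The variety of pairs $(F_1,F_2)$ with $F_1F_2\in V$ has dimension at most $g+5$ and is stable under $\GL_2$. Each $F_2$ that occurs has an orbit of dimension $4$, so the fibre above it has dimension $j\leq g+1$. The $F_2$ with a given value of $j$ form a constructible set of dimension at most $g+5-j$. By the trivial bound, they give rise to
\[
\ll B_1^jB_2^{g+5-j}\leq B_1^{g+1}B_2^4\ll B^{g+1}B_2^{3-g}\ll B^{g+3/2}
\]
pairs.
\end{proof}

We can now complete the proof of Proposition \ref{prop:main}. By Lemmas \ref{lem:small} and \ref{lem:classify}, we may assume that $V$ is defined over $\QQ$, has dimension $g+4$ and is not contained in $\cI$. By Lemma \ref{lem:small} again, we need only count smooth points of $V$. The roots form an \'etale cover of the smooth locus, so the Galois group of such a point is a subgroup of the Galois group of the generic form over $\QQ(V)$.

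Recall that $J_f[2]$ is the group of subsets of even size of the roots, taken modulo complementation. Let $E$ be an elliptic curve in the generic Jacobian, and let $T_1,T_2$ be subsets representing a basis of $E[2]$. The four sets
\begin{equation}
\label{eq:partition}
T_1\cap T_2,\quad T_1\setminus T_2,\quad T_2\setminus T_1,\quad (T_1\cup T_2)^c
\end{equation}
form a partition of the roots that depends only on $E$. Their sizes all have the same parity, and at least three of them are non-empty.

Suppose first that $g\geq3$. Then $E$ is unique, so the Galois group preserves this partition. By Lemma \ref{lem:reducible} we may discard all $f$ with a factor of degree between $3$ and $n-3$. As $n\geq8$, the remaining forms are $f=F_1F_2$, where $F_1$ is primitive and irreducible of degree $n-j$, and $F_2$ is integral of degree $j\leq2$. The partition shows that $F_1$ has type $(k,r)$, where $k\leq4$ is the number of parts that meet its roots.

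If $k=1$, then two of the sets \eqref{eq:partition} would be singletons and one would be empty, contrary to the parity condition. If $k=2$, then $j\neq0$, since there is a third part, and so $j=2$ and $r=g$. If $k\geq3$, then $2\leq r\leq g$. Lemma \ref{lem:norm} now shows that there are $O(B_1^{g+3/2+\epsi})$ possible forms $F_1$ with $|F_1|\leq B_1$, apart from the composite ones when $g=3$ and $k=4$. In that case $r=2$ and $j=0$, so that $f\in\cI$. There are $O(B_2^3)$ forms $F_2$ with $|F_2|\leq B_2$. Summing over dyadic $B_1,B_2$ with $B_1B_2\ll B$, we obtain $O(B^{g+3/2+\epsi})$ forms $f$, which is satisfactory.

Now suppose that $g=2$. The two elliptic curves $E,E'$ are complementary, so $E'[2]$ is the orthogonal space of $E[2]$ under the Weil pairing. The sizes in \eqref{eq:partition} are $(2,2,2,0)$ or $(3,1,1,1)$, in some order. In the first case, $E[2]=E'[2]$. In the second, $E[2]$ and $E'[2]$ consist of the even subsets of two complementary triples. The Galois group therefore preserves a partition of the roots into three pairs or into two triples, and it has no element of order $5$.

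Lemma \ref{lem:reducible} disposes of the forms with a cubic factor, and there are $O(B^{3+\epsi})$ products of three quadratic forms. An irreducible quartic factor must have type $(2,2)$, so by Lemma \ref{lem:norm} the forms with such a factor also number $O(B^{3+\epsi})$. Finally, let $f$ be irreducible. If its primitive part has type $(3,2)$, then either $f\in\cI$, or $f$ is one of $O(B^{3+\epsi})$ forms, by Lemma \ref{lem:norm}(ii).

This leaves the type $(2,3)$. Here $f=G(P,Q)$ as in Lemma \ref{lem:pencil}, where $G$ is an irreducible integral quadratic form, $P$ and $Q$ are cubic, and $Y^2\ll B$. For given $X$ and $Y$, there are $O(B^3(XY)^{-3})$ choices of $G$, as in \eqref{eq:countG}. For fixed $G$, the map $(P,Q)\mapsto G(P,Q)$ is onto $\cP_6(\CC)$. The condition $f\in V$ thus confines $(P,Q)$ to a hypersurface of bounded degree, and by \eqref{eq:SZ} there are $O(X^3Y^4)$ such pairs. The contribution is $O(B^3Y)=O(B^{7/2})$. Summing over $X$ and $Y$, we have proved the proposition. \qed

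\section{Proof of the main theorems}
\label{sec:main}

Our first task is to show that, for a given $\epsi$, finitely many of the varieties in Proposition \ref{prop:main} contain almost all the exceptional forms. Let $H$ be the local system with fibres $H_1(J_f,\ZZ)$. For an irreducible closed subvariety $Z\subset\cU$, let $\Gamma_Z\subset\Sp_{2g}(\ZZ)$ be the monodromy group of $H$ on the smooth locus $Z^{\mathrm{sm}}$. Let $\cA(Z)\subset\End(H_\QQ)$ be the algebra of elements that commute with a subgroup of finite index in $\Gamma_Z$, and put $a(Z)=\dim\cA(Z)$. When $Z$ is a point, $a(Z)=4g^2$.

The groups $\Gamma_Z$ are finitely generated. As $Z$ runs over the varieties of degree at most $D$, they fall into finitely many conjugacy classes in $\Sp_{2g}(\ZZ)$. Indeed, the sets $Z^{\mathrm{sm}}(\CC)$ belong to one semialgebraic family. By Hardt's theorem \cite{Hardt}, this family is topologically trivial over each of finitely many connected pieces of its base.

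\begin{lemma}
\label{lem:cover}
Let $Z\subset\cU$ be irreducible and closed, of degree at most $D$. The integral forms $f\in Z$ with
\[
|f|\leq B\quad\text{and}\quad\rank\End(J_f)>a(Z)
\]
lie on $O_D(B^\epsi)$ proper irreducible subvarieties of $Z$, of degree $O_D(1)$.
\end{lemma}

\begin{proof}
We may assume that $r=\dim Z\geq1$. By Minkowski's bound for finite groups of integer matrices, the Galois group acts on $\End(J_f)$ through a group of order at most $c=c(g)$. Let $M$ be an integer so large that $(n+2)M^{-1/(n+1)}\leq\epsi/2$.

Up to conjugacy, the groups $\Gamma_Z$ with $\deg Z\leq D$ have only finitely many subgroups $\Gamma'$ of index at most $cM$. The commutant of each $\Gamma'$ in $\End(H_\QQ)$ has dimension at most $a(Z)$. We may therefore fix a prime $\ell$, depending only on $g$, $D$ and $\epsi$, such that the same bound holds for its commutant in $\End(H/\ell H)$.

Let $\widetilde\cU\to\cU$ be the $\GL_{2g}(\FF_\ell)$-torsor of bases of $J_f[\ell]$. A form $f$ as in the lemma lifts to a rational point of $\cU_G=\widetilde\cU/G$, where $G$ is the image of the Galois representation on $J_f[\ell]$. There are $O_D(1)$ possible groups $G$, and we fix one. Since $\End(J_f)/\ell$ acts faithfully on $J_f[\ell]$, the group $G$ has a subgroup $G'$ of index at most $c$ whose commutant has dimension greater than $a(Z)$.

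The irreducible components $Z'$ of the preimage of $Z$ in $\cU_G$ correspond to the orbits of $\Gamma_Z$ on $\GL_{2g}(\FF_\ell)/G$. Each of them has degree greater than $M$ over $Z$. Otherwise a subgroup of index at most $cM$ in $\Gamma_Z$ would reduce into a conjugate of $G'$, contradicting the choice of $\ell$.

Regard $\cP_n$ as an affine chart of $\PP^{n+1}$, and let $\pi:Y\to\PP^{n+1}$ be the normalization of $\PP^{n+1}$ in $\cU_G$. This is a finite morphism over $\QQ$, so $\pi^*\mathcal O(k)$ is very ample for some $k$. In the resulting projective embedding of $Y$, which does not depend on $Z$, our lifts have height $O_D(B^k)$. The closure of each $Z'$ has degree at least $k^rM$ and at most $O_D(1)$. By Lemma \ref{lem:broberg}, the lifts on $Z'$ lie on
\[
O_D\big(B^{(r+1)M^{-1/r}+\epsi/2}\big)=O_D(B^\epsi)
\]
divisors of bounded degree. The images under $\pi$ of their components are the required subvarieties.
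\end{proof}

For $T\geq1$, let $\Sigma_T$ be the set of $f$ such that $J_f$ has an exceptional endomorphism $\psi$ with $\Tr(\psi\psi^\dagger)\leq T$, the trace being taken on $H$. The endomorphisms that satisfy this bound form a finite unramified scheme over $\cU$, in which the exceptional ones are open and closed. Thus $\Sigma_T$ is closed and invariant.

\begin{lemma}
\label{lem:hodge}
For every $D$ there is a $T$ with the following property. Let $Z\subset\cU$ be irreducible and closed, of degree at most $D$ and not contained in one orbit. If $Z$ contains an exceptional form $f$ with $\rank\End(J_f)\leq a(Z)$, then $Z\subset\Sigma_T$.
\end{lemma}

\begin{proof}
We use the following results of Deligne \cite[\S\S4.1--4.2]{Deligne}. The identity component of the Zariski closure of $\Gamma_Z$ is semisimple, and so is its commutant $\cA=\cA(Z)$. On a finite \'etale cover of $Z^{\mathrm{sm}}$, the algebra $\cA$ is a Hodge substructure of each fibre of $\End(H_\QQ)$, and its Hodge structure does not depend on the point. Its elements of type $(0,0)$ therefore give elements of $\End^0$ of the Jacobians along $Z^{\mathrm{sm}}$, and by continuity at all points of $Z$.

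The circle group defining the Hodge structure acts on $\cA\otimes\RR$ by automorphisms. Being connected, it fixes the centre, so the centre of $\cA$ has type $(0,0)$. We claim that if the centre is $\QQ$, then all of $\cA$ has type $(0,0)$. In this case we may write $H_\CC=M_1\otimes M_2$, with $\cA\otimes\CC=\End(M_1)$. The grading operator $\gamma$ of the Hodge structure on $H_\CC$ induces a derivation of $\End(M_1)$, which is inner. Hence $\gamma=\gamma_1\otimes1+1\otimes\gamma_2$. Since $\gamma$ is diagonalizable with only two eigenvalues, one of the $\gamma_i$ is scalar. The Hodge structure on $\cA$ is constant, so $\gamma_1$ is constant up to adding scalars. If it were not scalar, then $\gamma_2$ would be scalar at every point, and $\gamma$ would be constant. By Torelli's theorem, $Z$ would then lie in one orbit. So $\gamma_1$ is scalar, which proves the claim.

Let $\cA_0$ be the centre of $\cA$ if this is larger than $\QQ$, and let $\cA_0=\cA$ otherwise. Then $\cA_0$ has type $(0,0)$ and is determined by $\Gamma_Z$. We check that it contains an exceptional endomorphism. For $g\geq3$ this is clear, since $a(Z)\geq2$.

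For $g=2$, we need a zero divisor in $\cA_0$, so we may assume that the centre of $\cA$ is a field $K$. If $K\neq\QQ$, then $\dim_KH_\QQ\leq2$, so either $\cA=K$, or $\cA=\End_K(H_\QQ)$. In the latter case the connected monodromy group would be commutative, hence trivial, and the centre of $\cA$ would be $\QQ$. Thus $\cA_0=\cA$, whether or not $K=\QQ$. It follows that $\cA$ embeds in $\End^0(J_f)$, and the hypothesis on the rank makes the two algebras equal. As $J_f$ is not simple, $\cA$ has a zero divisor.

Choose an integral exceptional element $\psi\in\cA_0$ for each of the finitely many conjugacy classes of groups $\Gamma_Z$ that occur. The quantity $\Tr(\psi\psi^\dagger)$ is unchanged under conjugation by $\Sp_{2g}(\ZZ)$, and we take $T$ to be its maximum.
\end{proof}

We apply Lemma \ref{lem:cover} to $\cU$, then to each subvariety that it produces, and so on. The process ends after at most $n+1$ steps. On redefining $\epsi$, we obtain $O(B^\epsi)$ varieties $Z$ of degree $O(1)$, such that every integral $f\in\cU$ with $|f|\leq B$ lies on one of them for which $\rank\End(J_f)\leq a(Z)$.

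An orbit is a non-linear variety of dimension $4$ and bounded degree. So by \eqref{eq:pila}, the $Z$ that lie in an orbit contribute $O(B^{7/2+2\epsi})$ forms altogether. By Lemma \ref{lem:hodge}, all other exceptional forms with $|f|\leq B$ lie in $\Sigma_T$, where $T$ depends only on $g$ and $\epsi$. Applying Proposition \ref{prop:main} to the components of $\Sigma_T$, we conclude that
\begin{equation}
\label{eq:error}
\#\{f\in\cP_n(\ZZ)\setminus\cI;\ |f|\leq B,\ f\text{ exceptional}\}\ll B^{g+2-\delta_g+\epsi}.
\end{equation}
It remains to count the forms in $\cI$.

\begin{lemma}
\label{lem:mainterm}
The series \eqref{eq:constant} converges, and
\[
N(\cI,B)=c_gB^{g+2}+O\big(B^{g+2-\delta_g+\epsi}\big).
\]
\end{lemma}

\begin{proof}
The pencils $\langle P,Q\rangle\subset\cP_2$ for which $f=G(P,Q)$ correspond to the involutions in $\PGL_2$ that permute the roots of $f$ without fixing any of them. There are $O(1)$ such pencils. If the stabilizer of the set of roots has order $2$, then the pencil is unique, and for integral $f$ it is spanned by a lattice $\Lambda\in\cL$. For the other $f\in\cI$, the stabilizer has order at least $4$. It belongs to one of finitely many conjugacy classes, and it has at most $n/4$ free orbits among the roots. These forms lie in an invariant set of dimension at most $\lfloor n/4\rfloor+4\leq g+3$. By Lemma \ref{lem:small}, we thus have
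\[
N(\cI,B)=\sum_{\Lambda\in\cL}N_\Lambda(B)+O\big(B^{g+2-\delta_g+\epsi}\big),
\]
where $N_\Lambda(B)$ counts the integral forms $f=G(P,Q)\in\cU$ with $|f|\leq B$, and $P,Q$ is a reduced basis of $\Lambda$.

Put $k=g+1$ and $\kappa=k(k+1)/2$, so that $\kappa\geq k+3$. By Lemma \ref{lem:pencil}, the coefficients $a_i$ of $G$ are integers. The condition $|f|\leq B$ confines them to a convex body of volume $v(\Lambda)B^{k+1}$, inside a box with sides
\[
B_i\asymp BX^{i-k}Y^{-i}\qquad(0\leq i\leq k).
\]
In particular, $v(\Lambda)\ll(XY)^{-\kappa}$. There are $O((XY)^3)$ lattices for given $X$ and $Y$, so the series converges.

If $a_{k-1}=a_k=0$, then $P^2\mid f$. Hence $N_\Lambda(B)=0$ unless $XY^{k-1}\leq CB$, for a suitable constant $C$. In this range we have $B_0\gg\dotsb\gg B_{k-1}\gg1$ and $B_k\ll B_{k-1}$. The number of integer points in the convex body then differs from its volume by $O(B_0\dotsm B_{k-1})$. The same bound holds for the number of points where the discriminant of $f$ vanishes. This follows from \eqref{eq:SZ}, since that discriminant is a non-zero polynomial in the $a_i$ when $P$ and $Q$ have no common root. Thus
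\[
N_\Lambda(B)=v(\Lambda)B^{k+1}+O\big(B^kY^k(XY)^{-\kappa}\big).
\]
The error terms add up to
\[
\ll B^k\sum_{X\leq Y\ll B}X^{3-\kappa}Y^{k+3-\kappa}\ll B^k\log B.
\]
Finally, the sum of $v(\Lambda)B^{k+1}$ over the lattices with $XY^{k-1}>CB$ is
\[
\ll B^k\sum_{X\leq Y}X^{4-\kappa}Y^{k+2-\kappa}\ll B^k.\qedhere
\]
\end{proof}

Every $f\in\cI$ is exceptional and has a non-simple Jacobian. Conversely, the forms counted by $S_g(B)$ are exceptional for all $g\geq2$, as are those counted by $E_g(B)$ for $g\geq3$. Theorems \ref{thm:simple} and \ref{thm:end} therefore follow from \eqref{eq:error} and Lemma \ref{lem:mainterm}.

\section{Concluding remarks}
\label{sec:remarks}

The obstacle to proving Theorem \ref{thm:end} for $g=2$ is real multiplication. The Humbert surfaces give invariant hypersurfaces in $\cP_6$, which have the maximal dimension $g+4$. When the discriminant is congruent to $5$ modulo $8$, the generic Galois group is primitive, so the norm form estimates of Section \ref{sec:prelim} do not apply. The reduction in Section \ref{sec:main} remains valid, and the question is whether each of these hypersurfaces has $O(B^{4-\delta})$ integer points outside $\cI$, for some absolute $\delta>0$.

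We do not expect our error terms to be optimal. The forms $xz\,h(x^2,z^2)$ supply about $B^{g+1}$ curves with an automorphism of order four, and it is natural to ask whether the error in Theorem \ref{thm:end} is $O(B^{g+1+\epsi})$. The main loss occurs in Lemma \ref{lem:small}, which uses nothing about $V$ except its invariance. A classification of the exceptional varieties of dimension $g+3$, extending Lemma \ref{lem:classify}, would be the first step towards such an improvement.

\end{document}
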